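\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\bb}{b^{(2)}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Tr}{Tr}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

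\title[The Atiyah conjecture in degree one]{The Atiyah conjecture in degree one\\ for sofic relatively hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a finitely generated sofic group whose finite subgroups have order dividing $m$, and suppose that $G$ is hyperbolic relative to subgroups with vanishing first $\ell^2$-Betti number. We prove that $\bb_1(G)\in\frac1m\Z$, as the strong Atiyah conjecture predicts. Nothing is assumed about the von Neumann rank function of the peripheral subgroups. We also show that $G$ is hyperbolic relative to a family which contains all its maximal non-amenable subgroups with $\bb_1=0$, up to conjugacy, and which carries all its higher $\ell^2$-Betti numbers. The proof attaches an arithmetic height to spaces of Dirichlet functions. By lowering this height we reach a peripheral structure for which the first $\ell^2$-Betti number is minus an Euler characteristic.
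\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and motivation}

The group algebra of a countable group $G$ carries a distinguished Sylvester matrix rank function, the von Neumann rank $\rk_G$. The Atiyah problem \cite{At} asks which values it takes. Irrational values occur \cite{Au,PSZ}, already for the lamplighter group \cite{Gr}, and understanding them is one of the motivations of the work of Ara and Claramunt on rank functions on crossed products \cite{AC}. These examples depend on finite subgroups of unbounded order. If the order of every finite subgroup divides $m$, the strong Atiyah conjecture predicts that all ranks lie in $\frac1m\Z$.

The conjecture is known for Linnell's class \cite{Li} and for locally indicable groups \cite{JL}; see also \cite{Ja,GoG}. Very recently Bunina, Miasnikov and Muliarchyk proved it for torsion-free subgroups of hyperbolic groups, using the Baum--Connes conjecture \cite{BMM}. For a hyperbolic group with torsion they obtain a common denominator, and they explain why traces of projections alone cannot give the predicted one.

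Here we study the ranks of Fox Jacobians, which compute the first $\ell^2$-Betti number. This case decides Atiyah's original question for universal covers of closed $4$-manifolds. It appears to be unknown whether $\bb_1$ of a finitely presented group can be irrational.

We prove the conjecture in degree one, with the predicted denominator, for sofic relatively hyperbolic pairs. Let $G$ be finitely generated, sofic and hyperbolic relative to $\cP$, with all finite subgroups of order dividing $m$. Let $\cH\supseteq\cP$ be any finite family of infinite finitely generated subgroups, possibly distorted. We show that
\[
\bb_1(G,\cH)\in\tfrac1m\Z .
\]
In particular $\bb_1(G)\in\frac1m\Z$ when the peripheral subgroups have $\bb_1=0$. They may be, for instance, amenable groups, Kazhdan groups or products of two infinite groups, and they need not be known to satisfy any form of the Atiyah or Baum--Connes conjectures. In the presence of torsion the statement is new even for residually finite hyperbolic groups.

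The proof also explains where the number comes from. There is a peripheral structure $\cQ$, coarser than $\cH$, such that
\[
\bb_1(G,\cH)=\bb_1(G,\cQ)=-\chi(G,\cQ),\qquad \bb_k(G,\cQ)=0\quad(k\neq1).
\]
It follows that a sofic hyperbolic group has only finitely many conjugacy classes of maximal non-amenable subgroups with $\bb_1=0$, that these are quasiconvex, and that they account for all its $\ell^2$-Betti numbers of degree at least two. It also follows that a finitely generated subgroup $H$ of such a group lies in a quasiconvex subgroup of infinite index as soon as $\bb_1(H)<\bb_1(G)$.

We work with Dirichlet functions, which form a Hilbert module of dimension $1+\bb_1$ and are stable under truncation. If the continuous ones separate the boundary, the higher relative $\ell^2$-Betti numbers vanish. Otherwise we collapse the sets of points that they fail to separate. The obstacle is that such sets might accumulate on one another. We show that gluing two nearby sets lowers a nonnegative height by a large multiple of the dimension lost. All accumulation can therefore be removed at an arbitrarily small cost in dimension.

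Several earlier ideas enter. The equivalence relation on the boundary defined by $\ell^p$-cohomology, and the connectedness of its classes, come from Gromov \cite{Gro} and Bourdon--Kleiner \cite{BK}. Our height is a sofic version of the height of a rational subspace \cite{Sch}. It is used in the manner of slopes of lattices \cite{Gra}, and it is nonnegative for the reason that underlies L\"uck approximation \cite{Lu94}. Building flows of finite energy from random paths is classical \cite{LP}, and the vanishing theorem is in the spirit of \cite{Pa}. Maximal subgroups with $\bb_1=0$ are closely related to the results of \cite{PT}, and $L^2$-closures of subgroups are studied in \cite{AJ}.

We do not settle the degree one problem for all finitely presented groups. Soficity is used only for the height, but it is a real restriction, since non-sofic hyperbolic groups exist \cite{ST}.

Section \ref{s:back} fixes notation and recalls the results we use. Section \ref{s:height} introduces the height and proves the key inequality (Proposition \ref{p:height}). The new peripheral structure is constructed in Section \ref{s:main}, and the vanishing theorem is proved in Section \ref{s:vanish}. Section \ref{s:values} contains the main result (Theorem \ref{t:main}) and its consequences.

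\section{Background and preliminaries}\label{s:back}

Throughout, $G$ is an infinite group with a finite generating set $S$. A \emph{family} is a finite, possibly empty, family of infinite subgroups of $G$. We write $g\to\infty$ when $g$ leaves every finite set. Hilbert spaces are real, and $\dim$ is the von Neumann dimension of the complexification. Our reference for $\ell^2$-invariants is \cite{Lu}.

\subsection{Dirichlet functions}

For a family $\cH$, the coned-off Cayley graph $\Gamma(\cH)$ has vertex set $V=G\sqcup\bigsqcup_{H\in\cH}G/H$ and edge set $E=G\times I$, where $I=S\sqcup\cH$. The edge $(g,s)$ goes from $g$ to $gs$, and $(g,H)$ goes from $g$ to $gH$. Thus $G$ acts freely on $E$ from the left. Put
\[
\cD(\cH)=\{f\colon V\to\R \mid df\in\ell^2(E)\}.
\]
We identify a subspace containing the constants with its image under $d$. Then $\cD(\cH)$ is the orthogonal complement in $\ell^2(E)$ of the cycles of $\Gamma(\cH)$. If $u,v\in V$ are at distance $n$, then
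\begin{equation}\label{e:path}
\sum_{g\in G}|f(gu)-f(gv)|^2\le n^2\|df\|^2 .
\end{equation}
In particular, the value of $f$ at a cone vertex is its limit along the stabilizer of that vertex, so $f$ is determined by its restriction to $G$.

The number $\bb_k(G,\cH)$ is the dimension of $H_k(G,\cH;\mathcal N(G))$. There is an exact sequence, with coefficients in $\mathcal N(G)$,
\begin{equation}\label{e:les}
\cdots\to H_{k+1}(G,\cH)\to\bigoplus_{H\in\cH}H_k(H)\to H_k(G)\to H_k(G,\cH)\to\cdots,
\end{equation}
whose terms of degree zero have dimension zero. A classifying pair for $(G,\cH)$ can be chosen with one relative $0$-cell and $|I|$ relative $1$-cells. Its first boundary map has rank one, and the image of the second is the module of cycles of $\Gamma(\cH)$. Hence
\begin{equation}\label{e:dim}
\dim\cD(\cH)=1+\bb_1(G,\cH).
\end{equation}

\subsection{Relatively hyperbolic groups}\label{ss:rh}

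Let $G$ be hyperbolic relative to a family $\cP$. The members of $\cP$ are finitely generated, and the cycles of $\Gamma(\cP)$ form a finitely generated $\Z G$-module \cite{Bo,Os}. Let $X$ be the cusped graph of \cite{GM}, obtained by attaching a combinatorial horoball to each coset $gP$. It is locally finite and hyperbolic, and $\partial=\partial X$ is the Bowditch boundary. We call the pair \emph{non-elementary} if $\partial$ has more than two points; then $G$ contains a non-abelian free group.

Let $T=T(\cP)=G\cup\partial$ be the closure of $G$ in $X\cup\partial X$. Fix a compatible metric $\varrho$, with open balls $B(x,\eps)$. The following properties are standard \cite{Bo,Ge,Hr,Tu98}.
\begin{enumerate}
\item[(T1)] For each $\eps>0$, all but finitely many $g\in G$ satisfy $g\big(T\setminus B(g^{-1},\eps)\big)\subseteq B(g,\eps)$.
\item[(T2)] There is $c$, with $0<c<\varrho(1,T\setminus\{1\})$, and for each $r>0$ a finite set $F_r\subseteq G$, such that $\varrho(x,y)\ge r$ implies $\varrho(\gamma^{-1}x,\gamma^{-1}y)\ge c$ for some $\gamma\in F_r$.
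\item[(T3)] Each $z\in\partial$ is either conical or parabolic, and not both. It is \emph{conical} if there are $g_n\to z$ in $G$ such that $g_n^{-1}z$ and $g_n^{-1}$ have different limits. It is \emph{parabolic} if its stabilizer $G_z$ is infinite and acts properly and cocompactly on $T\setminus\{z\}$.
\end{enumerate}
The parabolic points correspond to the cosets $gP$, so we regard $V$ as a subset of $T$. Since they are not conical,
\begin{equation}\label{e:null}
\varrho(gu,gv)\to0\quad\text{as }g\to\infty\qquad(u,v\in V).
\end{equation}

We also need the converse, due to Yaman \cite{Ya}; see \cite{Hr} for the version without finite generation of stabilizers. Let $T'$ be an equivariant metrizable compactification of $G$ satisfying (T1). Suppose that $T'\setminus G$ has more than two points, each conical or parabolic. Then $G$ is hyperbolic relative to a family $\cQ$ of representatives of the parabolic stabilizers, and $T'=T(\cQ)$. For the last equality, note that (T1) recovers the topology of $T'$ from the action on $T'\setminus G$.

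Finally, let $H$ be an infinite subgroup. If it has one limit point in $T$, then it fixes that point, which is parabolic. Otherwise it contains a loxodromic element, and it contains a non-abelian free group if it has more than two limit points \cite{Tu94,Tu98}. A loxodromic element $h$ generates a subgroup of finite index in a group $E(h)$ such that $G$ is hyperbolic relative to $\cP\cup\{E(h)\}$ \cite{Os2}.

\subsection{Sofic approximations}

A \emph{sofic approximation} is a sequence of finite sets $\Omega_n$ with permutations $i\mapsto ig$, for $g\in G$, with the following property. For fixed $g,h$, the proportion of $i$ with $(ig)h=i(gh)$ tends to $1$, and so does the proportion with $ig\ne i$ if $g\ne1$. We write $\E_i$ for the average over $\Omega_n$.

For finitely supported $\xi\in\R^E$ and $i\in\Omega_n$, let $\xi[i]\in\R^{\Omega_n\times I}$ be the push-forward of $\xi$ under $(g,s)\mapsto(ig,s)$. Associate to the equivariant operator $\delta_g\mapsto g\xi$ the matrices $\delta_i\mapsto\xi[i]$. This extends to a trace-preserving embedding of matrices over $\mathcal N(G)$ into matrices over a tracial ultraproduct of the algebras $M_{\Omega_n}(\mathbb C)$. Traces $\Tr$ are divided by $|\Omega_n|$, and $\|\cdot\|_2$ is the corresponding norm. For a matrix over $\Z G$, the normalized kernel dimensions of the associated finite matrices converge to the von Neumann dimension of its kernel \cite{ES,Th}.

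\section{The height of an invariant subspace}\label{s:height}

In this section $G$ is sofic, $\cP$ is any family, and $\cF$ denotes a closed invariant subspace of $\cD(\cP)$, with orthogonal projection $p$ on $\ell^2(E)$.

For a subgroup $L\le\Z^N$, let $\covol L$ be its covolume in its real span and $L^*$ its dual lattice in that span. We have $\covol L\ge1$, because the Gram determinant of a basis is a positive integer. If $\lambda_1,\dots,\lambda_k\in L^*$ are linearly independent, then $L'=L\cap\{\lambda_1,\dots,\lambda_k\}^\perp$ has corank $k$ in $L$, and
\begin{equation}\label{e:covol}
\covol L'=\covol L\cdot\covol\Big(L^*\cap\sum_j\R\lambda_j\Big)\le\covol L\cdot\prod_j\|\lambda_j\| .
\end{equation}

\begin{definition}
A \emph{model} of $\cF$ is a sofic approximation $(\Omega_n)$ with subgroups $L_n\le\Z^{\Omega_n\times I}$ such that the projections $p_n$ onto $\R L_n$ satisfy $\E_i\|p_n\xi[i]\|^2\to\|p\xi\|^2$ for all finitely supported $\xi$. The \emph{height} $\hgt\cF\in[0,\infty]$ is the infimum over all models of
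\[
\liminf_n\frac{\log\covol L_n}{|\Omega_n|}.
\]
\end{definition}

By polarization, a model satisfies
\begin{equation}\label{e:model}
\E_i\|p_n\xi[i]-\chi[i]\|^2\to\|p\xi-\chi\|^2
\end{equation}
for all finitely supported $\xi,\chi$. Thus $(p_n)$ represents $p$ in the ultraproduct.

\begin{lemma}\label{l:height}
The height is lower semicontinuous for strong convergence of projections. It is finite if $\cF$ is the orthogonal complement of finitely many orbits of finitely supported integer vectors.
\end{lemma}

\begin{proof}
The first assertion follows by a diagonal choice of models, which also shows that a finite height is attained. For the second, let $\xi_1,\dots,\xi_k$ be the vectors, and let $L_n$ consist of the integer vectors orthogonal to all $\xi_j[i]$. By \eqref{e:covol}, $\log\covol L_n=O(|\Omega_n|)$. Along any free ultrafilter, $(p_n)$ represents a subprojection of $p$. The two have the same trace, by the convergence of kernel dimensions, so they are equal.
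\end{proof}

A \emph{point} for $\cF$ is a functional $\ell(f)=f(1)+\langle\xi,df\rangle$ on $\cF$, with $\xi\in\ell^2(E)$. The group acts on points by $(g\ell)(f)=f(g)+\langle g\xi,df\rangle$. It preserves the distance $\|\ell-\ell'\|=\|p(\xi-\xi')\|$. We call $\ell$ \emph{recurrent} if for every $\gamma>0$ there are infinitely many $a\in G$ with $\|a\ell-\ell\|<\gamma$.

Recurrent points need not have integer coordinates, but the next result shows that they behave as if they did.

\begin{proposition}\label{p:height}
Let $\ell,\ell'$ be recurrent points for $\cF$ with $\|\ell-\ell'\|<\eps<1$, and put
\[
\cF'=\{f\in\cF\mid (g\ell)(f)=(g\ell')(f)\text{ for all }g\in G\}.
\]
Then $\hgt\cF'\le\hgt\cF-(\dim\cF-\dim\cF')\log(1/\eps)$.
\end{proposition}

\begin{proof}
We may assume that $\hgt\cF<\infty$. Take a model $(\Omega_n,L_n)$ with $|\Omega_n|^{-1}\log\covol L_n\to\hgt\cF$. Let $\xi,\xi'$ represent $\ell,\ell'$, and put $x=p(\xi-\xi')$.

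\emph{Step 1: making $x$ integral.} Fix $\gamma>0$. Choose an integer $b\geq 1$ and a finitely supported $\zeta$ with values in $\frac1b\Z$ and $\|\zeta-\xi\|<\gamma$. Given $N$, choose a set $\Sigma$ of $N$ elements $a$ with $\|a\ell-\ell\|<\gamma$. Let $\pi_a$ be the integer chain of a path from $1$ to $a$. Since $\pi_a+a\xi$ represents $a\ell$,
\[
\|p(\pi_a+a\zeta-\zeta)\|<3\gamma\qquad(a\in\Sigma).
\]

Give the points of $\Omega_n$ independent uniform labels in $[0,1]$. Let $a(i)\in\Sigma$ minimize the label of $ia$, and set
\[
\zeta_i=\pi_{a(i)}[i]+\zeta[ia(i)],\qquad D=\{ia(i)\mid i\in\Omega_n\}.
\]
For all but $o(|\Omega_n|)$ indices $i$, the element $a(i)$ is uniform in $\Sigma$, and $\zeta[ia]=(a\zeta)[i]$ for every $a\in\Sigma$. So the expectation of $\E_i\|p_n(\zeta_i-\zeta[i])\|^2$ is at most $9\gamma^2+o(1)$. Separating labels below and above $N^{-1/2}$, we see that the expected density of $D$ is at most $N^{-1/2}+e^{-\sqrt N}+o(1)$. Fix labels for which both quantities are at most three times these bounds.

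The vectors $\zeta[j]$, $j\in D$, pair integrally with a subgroup of $L_n$ of index at most $b^{|D|}$. So do all the $\zeta_i$. Do the same for $\ell'$, and put $\lambda_i=p_n(\zeta_i-\zeta_i')$. Since $b$ does not depend on $N$, we can let $n\to\infty$, then $N\to\infty$, then $\gamma\to0$, and take a diagonal sequence. We obtain a model, still denoted $(\Omega_n,L_n)$ and still attaining the height, with vectors $\lambda_i\in L_n^*$ such that
\begin{equation}\label{e:lambda}
\E_i\|\lambda_i-\chi[i]\|^2\to\|x-\chi\|^2
\end{equation}
for all finitely supported $\chi$. Here we have used \eqref{e:model}. Taking $\chi$ close to $x$ gives $\E_i(\|\lambda_i\|-\|x\|)^2\to0$. As $\|x\|<\eps$, the indices with $\|\lambda_i\|>\eps$ contribute $o(1)$ to $\E_i\|\lambda_i\|^2$.

\emph{Step 2: cutting the lattice.} Fix $0<\sigma<1$. Among the $\lambda_i$ of norm at most $\eps$, select vectors one at a time, each at distance at least $\sigma$ from the span of the previous ones, for as long as possible. Let $J$ be the set of selected indices, $q_n$ the projection onto the span of the selected vectors, and $L_n'=L_n\cap\ker q_n$. Then $L_n'$ spans the range of $p_n-q_n$, and by \eqref{e:covol}
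\begin{equation}\label{e:cut}
\covol L_n'\le\eps^{|J|}\covol L_n .
\end{equation}

Let $p'$ be the projection onto $\cF'$, represented in the ultraproduct by projections $p_n'$, and let $q\le p$ be represented by $(q_n)$. Write $x$ also for the closed operator $\delta_g\mapsto gx$, whose range projection is $p-p'$. Let $\Lambda$ and $\Lambda_J$ be the matrices with columns $\lambda_i$ for $i\in\Omega_n$ and for $i\in J$, respectively.

We claim that $p'q=0$. By \eqref{e:lambda}, $\|p_n'\Lambda_J\|_2\le\|p'_n\Lambda\|_2\to\|p'x\|_2=0$ along the ultrafilter. The product of the singular values of $\Lambda_J$ is at least $\sigma^{|\Omega_n|}$, and the sum of their squares is at most $|\Omega_n|$. This bounds the number of singular values below any $s\in(0,1)$, and gives
\[
\|p_n'q_n\|_2^2\le s^{-2}\|p_n'\Lambda_J\|_2^2+\frac{1+\log(1/\sigma)}{\log(1/s)} .
\]
Passing to the limit and letting $s\to0$ proves the claim.

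Thus $e=p-p'-q$ is a projection. By the stopping rule, $\|(1-q_n)\Lambda\|_2\le\sigma+o(1)$, so $\|ex\|_2\le\sigma$. As $e$ lies under the range projection of $x$, for every $s>0$ we have
\[
\Tr e\le\sigma^2/s^2+\Tr 1_{(0,s)}(|x^*|).
\]
Hence $\Tr e\to0$ as $\sigma\to0$. A diagonal sequence of the $L_n'$ is therefore a model of $\cF'$ with $|J|/|\Omega_n|\to\dim\cF-\dim\cF'$. Now apply \eqref{e:cut}.
\end{proof}

\section{The main construction}\label{s:main}

In this section $(G,\cP)$ is a non-elementary relatively hyperbolic pair and $\cD=\cD(\cP)$. We also fix a set $\cS_0$ consisting of finitely many orbits of pairs $\{z,z'\}$ of distinct parabolic points. It serves to treat distorted subgroups, and it may be empty.

\subsection{Admissible sets}

Put $\kappa=c/40$. By uniform continuity of the finitely many exceptions to (T1), we can choose $0<\eta\le\kappa$ with the following property: if $\varrho(x,y)\le2\eta$ and $\varrho(\gamma^{-1}x,\gamma^{-1}y)\ge c$, then $\gamma$ satisfies the inclusion in (T1) for $\eps=\kappa$. In that situation $\gamma\neq1$, and one of $x,y$ lies in $B(\gamma,\kappa)$. Hence
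\begin{equation}\label{e:ping}
\gamma\big(T\setminus B(\gamma^{-1},\kappa)\big)\subseteq B(x,4\kappa).
\end{equation}

Using \eqref{e:null}, fix a finite set $V_0\subseteq V$ containing:
\begin{itemize}
\item both endpoints of each edge of $\Gamma(\cP)$ whose endpoints are more than $\eta$ apart in $T$;
\item each member of $\cS_0$ of diameter greater than $\eta$;
\item the exceptions to (T1) for $\eps=\eta$.
\end{itemize}
A set is \emph{$\eta$-connected} if any two of its points are joined by a finite chain in the set with steps of length at most $\eta$.

\begin{definition}
A closed set $A\subseteq T$ with at least two points is \emph{admissible} if each translate of $A$ either meets $V_0$ or is $\eta$-connected. For $r>0$ we put
\[
N_r(A)=\{g\in G\mid\diam g^{-1}A\ge r\}.
\]
\end{definition}

The members of $\cS_0$ are admissible. By (T1), $N_r(A)$ accumulates only at points of $A$. By (T2), $N_c(A)\neq\emptyset$ and $N_r(A)\subseteq N_c(A)F_r^{-1}$. If $z\in A$ is conical, the sequence in (T3) eventually lies in some $N_r(A)$.

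\begin{lemma}\label{l:flow}
For each $r>0$ there is a compact set $\cK_r\subseteq\ell^2(E)$ with the following property. If $A$ is admissible and $g\in N_r(A)$, there are $\theta\in\cK_r$ and finitely supported probability measures $\mu_n$ on $V$ such that:
\begin{enumerate}
\item[(a)] $\int f\,d\mu_n\to f(g)+\langle g\theta,df\rangle$ for every $f\in\cD$;
\item[(b)] every $h\in\operatorname{supp}\mu_n\setminus A$ has mass $2^{-n}$ and lies in $N_c(A)$, and $h^{-1}A$ is $\eta$-connected.
\end{enumerate}
\end{lemma}

\begin{proof}
By translation and (T2) we may assume that $g=1$ and $r=c$. We build a binary tree whose nodes are pairs $(h,w)$ with $h\in N_c(A)$ and $w\in T\setminus\{1\}$. The root is $(1,w)$ for any $w\in\partial$. A node is \emph{terminal} if $h^{-1}A$ meets $V_0$. It then has no children, and we assign to it a point of $A\cap hV_0$.

At any other node, $h^{-1}A$ is $\eta$-connected and has diameter at least $40\kappa$. Choose $x_1\in h^{-1}A$ with $\varrho(x_1,w)\ge20\kappa$. Following $\eta$-chains, choose $x_2,y_1,y_2\in h^{-1}A$ with
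\[
9\kappa\le\varrho(x_1,x_2)\le10\kappa,\qquad \eta\le\varrho(x_j,y_j)\le2\eta\quad(j=1,2).
\]
Take $\gamma_j\in F_\eta$ with $\varrho(\gamma_j^{-1}x_j,\gamma_j^{-1}y_j)\ge c$. The children are $(h\gamma_j,\gamma_j^{-1})$ for $j=1,2$.

The set $W(h,w)=h(T\setminus B(w,\kappa))$ contains $h$. By \eqref{e:ping}, the sets attached to the two children lie in $hB(x_1,4\kappa)$ and $hB(x_2,4\kappa)$. So they are disjoint subsets of $W(h,w)$. Consequently, the nodes of a given generation have distinct first coordinates.

Start with unit mass at the root and divide mass equally between children. Mass reaching a terminal node is moved to the assigned point and stays there. Let $\mu_n$ be the distribution on $V$ after $n$ generations. Then (b) holds.

We have $\mu_{n+1}-\mu_n=\partial\theta_n$, with $\theta_n=2^{-n}\sum_h h\nu_h$. Here $h$ runs over at most $2^n$ distinct elements, and the $\nu_h$ come from a fixed finite set of finitely supported chains. Hence $\|\theta_n\|\le C2^{-n/2}$, with $C$ independent of $A$. Moreover each $\theta_n$ has only finitely many possible values, and the same is true of a chain $\theta_{-1}$ with boundary $\mu_0-\delta_1$. So $\theta=\sum_{n\geq -1}\theta_n$ lies in a fixed compact set, and it satisfies (a).
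\end{proof}

Matrix coefficients of $\ell^2(E)$ vanish at infinity. By compactness, for every $f\in\cD$,
\begin{equation}\label{e:decay}
\sup_{\theta\in\cK_r}|\langle g\theta,df\rangle|\to0\quad\text{as }g\to\infty .
\end{equation}

\subsection{Spaces of Dirichlet functions}

Let $A\subseteq\partial$ be admissible. We say that $f\in\cD$ \emph{has the value $t$ on $A$}, and write $f(A)=t$, if $f=t$ on $A\cap V$ and $f(g)\to t$ as $g\to\infty$ in $N_c(A)$. By \eqref{e:path}, the limit then holds in every $N_r(A)$. Since $A$ contains a parabolic or a conical point, $t$ is unique.

For an invariant set $\cS$ of admissible subsets of $\partial$, let $\cF(\cS)$ be the space of those $f\in\cD$ which have a value on every member of $\cS$. We call a function on $V$ \emph{continuous} if it extends continuously to $T$, and we then identify it with its extension.

\begin{lemma}\label{l:space}
The space $\cF(\cS)$ is closed, invariant, and stable under composition with Lipschitz maps $\R^k\to\R$. For $A\in\cS$, the functional $\ell_A(f)=f(A)$ is a recurrent point for $\cF(\cS)$. A continuous $f\in\cD$ lies in $\cF(\cS)$ if and only if it is constant on each member of $\cS$.
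\end{lemma}

\begin{proof}
If $f$ has a value on $A$, Lemma \ref{l:flow} gives
\begin{equation}\label{e:value}
f(A)=f(g)+\langle g\theta,df\rangle\qquad(g\in N_r(A)),
\end{equation}
where $\theta\in\cK_r$ depends on $A$ and $g$ but not on $f$. Conversely, suppose that the right-hand sides for $g\in N_c(A)$ and the values of $f$ on $A\cap V$ all equal $t$. Then $f(A)=t$ by \eqref{e:decay}. So $\cF(\cS)$ is closed and $\ell_A$ is a point. Invariance and stability under Lipschitz maps are clear.

Some $N_r(A)$ is infinite if $A$ contains a conical point. By \eqref{e:value}, the points $g^{-1}\ell_A$, $g\in N_r(A)$, lie in a compact set, and this implies recurrence. If $A$ contains a parabolic point $z$, then $\ell_A$ is evaluation at $z$ and is fixed by $G_z$.

A continuous function equal to $t$ on $A$ has the value $t$, because $N_c(A)$ accumulates only in $A$. Conversely, if $f$ is continuous and $f(A)=t$, then $f=t$ at the parabolic points of $A$ by definition, and at the conical ones by taking the limit along the sequence in (T3).
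\end{proof}

\begin{proposition}\label{p:cont}
The continuous functions are dense in $\cF(\cS)$.
\end{proposition}

\begin{proof}
Let $u,v\in V$ be separated by $\cF(\cS)$. Let $k$ minimize $\|dk\|$ among the functions in $\cF(\cS)$ with $k(u)=1$ and $k(v)=0$. Then $dk$ is a multiple of the vector representing $f\mapsto f(u)-f(v)$, so these functions span a dense subspace. We show that $k$ is continuous. By truncation, $0\le k\le1$.

\emph{A maximum principle.} Fix $0<t<1$. Form a graph whose nodes are the vertices $x\in V$ with $k(x)>t$ and the sets $A\in\cS$ with $k(A)>t$. Vertices are adjacent as in $\Gamma(\cP)$, and $A$ is adjacent to those nodes that lie in $(A\cap V)\cup N_c(A)$. We claim that every vertex node is connected to $u$.

Otherwise, take a component which contains a vertex but not $u$. Let $k'$ equal $t$ on its vertices and $k$ elsewhere. Then $k'(u)=1$, $k'(v)=0$ and $\|dk'\|<\|dk\|$. Let $A\in\cS$. If $A$ is in the component, then so are $A\cap V$ and all but finitely many elements of $N_c(A)$, so $k'(A)=t$. If $A$ is a node outside the component, then $k'=k$ on $(A\cap V)\cup N_c(A)$. If $k(A)\le t$, then $k'(A)=k(A)$, because $|k'-k|\le(k-t)_+$. Thus $k'\in\cF(\cS)$, which contradicts minimality.

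\emph{An estimate.} Let $x\ne u$ be a vertex with $k(x)>t$. Let $C\subseteq T$ be the union of the nodes on a path from $x$ to $u$. We check that $C$ is admissible. Suppose that $hC$ misses $V_0$. Each set $hA$ on the translated path is $\eta$-connected, and adjacent vertices are within distance $\eta$. If $g\in N_c(A)$ is on the path, then $hg\notin V_0$ and $g^{-1}A$ has a point outside $B((hg)^{-1},\eta)$, so $\varrho(hg,hA)\le\eta$. Hence $hC$ is $\eta$-connected.

We have $k>t$ on $C\cap V$. Let $h_n\to\infty$ in $N_c(C)$, with every $h_n^{-1}C$ $\eta$-connected. Pass to a subsequence with $h_n\to a$ and $h_n^{-1}\to w$. Suppose that $\diam h_n^{-1}A\to0$ for every set $A$ on the path. By (T1), $h_n^{-1}$ then sends all these sets towards $w$, and also all vertices of the path except possibly $a$. This is impossible for $\eta$-connected sets of diameter at least $c$. So a further subsequence lies in some $N_r(A)$, and along it $k(h_n)\to k(A)>t$.

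It follows that the measures given by Lemma \ref{l:flow} for $C$ satisfy $\lim\int k\,d\mu_n\ge t$. By \eqref{e:decay}, we have proved the following for any $x_n\in V$ and $g_n\to\infty$:
\begin{equation}\label{e:oneside}
k(x_n)>t\ \text{ and }\ \inf_n\varrho(g_n^{-1}x_n,g_n^{-1}u)>0\quad\Longrightarrow\quad\liminf_nk(g_n)\ge t .
\end{equation}
There is a symmetric statement for sublevel sets, with $v$ in place of $u$.

\emph{Continuity.} Let $z$ be conical, with $g_n$ as in (T3). If $k$ has no limit at $z$, there are $0<s<t<1$ and vertices arbitrarily near $z$ at which $k>t$, and others at which $k<s$. Choose such vertices $x_n$ and $y_n$ so near $z$ that $g_n^{-1}x_n$ and $g_n^{-1}y_n$ tend to $\lim g_n^{-1}z$. Both $g_n^{-1}u$ and $g_n^{-1}v$ tend to the different point $\lim g_n^{-1}$. Then $t\le\liminf k(g_n)\le\limsup k(g_n)\le s$, a contradiction.

Let $z$ be parabolic, and suppose that $x_n\to z$ with $k(x_n)>t>k(z)$. Then $u\ne z$. Choose $g_n\in G_z$ with $g_n^{-1}x_n$ in a fixed compact subset of $T\setminus\{z\}$. Then $g_n\to\infty$ and $g_n^{-1}u\to z$, so $\liminf k(g_n)\ge t$ by \eqref{e:oneside}. But $k(g_n)\to k(z)$ by \eqref{e:path}. The opposite inequality is excluded in the same way.
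\end{proof}

Declare two points of $T$ equivalent if all continuous functions in $\cF(\cS)$ agree on them. The \emph{classes of $\cF(\cS)$} are the equivalence classes with more than one point. They lie in $\partial$, since $\cF(\cS)$ contains the indicator function of every element of $G$.

\begin{lemma}\label{l:class}
The classes of $\cF(\cS)$ are admissible. If $\cS^*$ is the set of classes, then $\cF(\cS^*)=\cF(\cS)$.
\end{lemma}

\begin{proof}
The set of classes is invariant, so it suffices to show that a class $A$ missing $V_0$ is $\eta$-connected. Suppose not. Then $A\subseteq U_1\cup U_2$, where $U_1,U_2$ are open, both meet $A$, both miss $V_0$, and $\varrho(U_1,U_2)>\eta$. By compactness there are continuous $f_1,\dots,f_n\in\cF(\cS)$ vanishing on $A$, with $\sum|f_j|\ge1$ outside $U_1\cup U_2$. Put $f=(1-\sum|f_j|)_+$.

The function $f1_{U_1}$ is continuous. It lies in $\cD$, because no edge joins $U_1$ to $U_2$. A member of $\cS$ on which $f\ne0$ lies in $U_1\cup U_2$. It therefore misses $V_0$, is $\eta$-connected, and lies in a single $U_j$. So $f1_{U_1}\in\cF(\cS)$ by Lemma \ref{l:space}. But it is not constant on $A$, a contradiction.

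By Lemma \ref{l:space}, the spaces $\cF(\cS^*)$ and $\cF(\cS)$ contain the same continuous functions. They are equal by Proposition \ref{p:cont}.
\end{proof}

\subsection{Removing accumulation}

By \eqref{e:null}, $N_c(A)$ is finite for $A\in\cS_0$. Hence
\[
\cF_0:=\cF(\cS_0)=\{f\in\cD\mid f(z)=f(z')\text{ for all }\{z,z'\}\in\cS_0\}.
\]
This is the orthogonal complement of finitely many orbits of cycles and paths.

\begin{proposition}\label{p:null}
Suppose that $G$ is sofic, and let $\eps>0$. There is a space $\cF=\cF(\cS)\subseteq\cF_0$ with $\dim\cF\ge\dim\cF_0-\eps$ which has, for each $r>0$, only finitely many classes of diameter at least $r$.
\end{proposition}

\begin{proof}
By Lemma \ref{l:height} we can choose $M>\hgt\cF_0/\eps$. Consider the spaces $\cF=\cF(\cS)\subseteq\cF_0$ with
\begin{equation}\label{e:slope}
\hgt\cF+M(\dim\cF_0-\dim\cF)\le\hgt\cF_0 .
\end{equation}
This collection contains $\cF_0$. It is closed under intersections of chains, because $\bigcap_j\cF(\cS_j)=\cF(\bigcup_j\cS_j)$ and the height is lower semicontinuous. Let $\cF$ be a minimal member. Since $\hgt\cF\ge0$, it has the required dimension. By Lemma \ref{l:class} we may take $\cS$ to be its set of classes.

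Suppose that infinitely many classes have diameter at least $r$. By \eqref{e:value}, their points $\ell_A$ lie in a compact set. The closed subsets of $T$ also form a compact space. So there are distinct classes $A,A'$ of diameter at least $r$, as close as we like in the Hausdorff metric, with $\|\ell_A-\ell_{A'}\|<e^{-M}$.

If they are close enough, then
\begin{equation}\label{e:link}
\varrho(gA,gA')\le\eta\qquad\text{for all }g\in G.
\end{equation}
Indeed, put $s=\min(r/3,\eta/2)$. Each of $A,A'$ has a point outside $B(g^{-1},s)$. This gives \eqref{e:link} unless $g$ is one of the finitely many exceptions to (T1) for $s$, and for those we use uniform continuity. It follows that $A\cup A'$ is admissible.

Let $\cF'$ be the space obtained by adding the translates of $A\cup A'$ to $\cS$. By \eqref{e:link},
\[
N_c(A\cup A')\subseteq N_{c/3}(A)\cup N_{c/3}(A'),
\]
and therefore
\[
\cF'=\{f\in\cF\mid f(gA)=f(gA')\text{ for all }g\in G\}.
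\]
The points $\ell_A,\ell_{A'}$ are recurrent, so $\cF'$ satisfies \eqref{e:slope} by Proposition \ref{p:height}. Since $A\ne A'$, it is a proper subspace of $\cF$. This contradicts minimality.
\end{proof}

\subsection{The new peripheral structure}

\begin{definition}
A family $\cQ$ is \emph{separating} if either $\cQ=\{G\}$, or $(G,\cQ)$ is a non-elementary relatively hyperbolic pair and the continuous functions in $\cD(\cQ)$ separate the points of $T(\cQ)$.
\end{definition}

\begin{proposition}\label{p:periph}
Let $\cF$ be as in Proposition \ref{p:null}. Let $\cQ$ consist of the stabilizers of representatives of the orbits of classes, and of those $P\in\cP$ whose parabolic point lies in no class. Then $\cQ$ is a separating family, its members outside $\cP$ are non-amenable, and
\[
\dim\cF\le\dim\cD(\cQ)\le\dim\cF_0 .
\]
\end{proposition}

\begin{proof}
Every class has a translate of diameter at least $c$, so $\cQ$ is finite. Let $A$ be a class and $Q$ its stabilizer. As $Q\subseteq N_{\diam A}(A)$, all limit points of $Q$ lie in $A$.

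\emph{The stabilizer of a class.} Let $z\in A$, and let $y_n\to z$ with $y_n\in G$. We claim that, after passing to a subsequence of $(y_n)$, there are $h_n\in Q$ tending to $z$ such that $h_n^{-1}y_n$ and $h_n^{-1}$ have different limits. If $z$ is parabolic, then $G_z\le Q$, because distinct classes are disjoint; the claim then follows from the cocompactness in (T3). If $z$ is conical, take $g_n$ as in (T3). The classes $g_n^{-1}A$ have diameter bounded below, so we may assume that they are all equal. Then $h_n=g_ng_1^{-1}$ works, for a subsequence of $(y_n)$ converging fast enough.

In particular, $A$ is the limit set of $Q$. It has more than two points. Indeed, an admissible pair in $\partial$ must contain a parabolic point $z$, and the $G_z$-orbit of the other point is infinite. So $Q$ contains a free group of rank two.

Let $|\cdot|$ denote the distance from $1$ in the cusped graph, and put
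\[
D=\{y\in G\mid |y|\le|h^{-1}y|\text{ for all }h\in Q\}.
\]
Then $QD=G$. If $y_n\in D$ tended to a point of $A$, the claim would bound the Gromov product of $h_n^{-1}y_n$ and $h_n^{-1}$. This would give $|y_n|\ge|h_n^{-1}y_n|+|h_n|-O(1)$, which is impossible. So $\overline D$ is a compact subset of $T\setminus A$. By (T1), its $Q$-translates accumulate only in $A$. Their union is thus closed in $T\setminus A$, and it is dense. Hence $Q$ acts properly and cocompactly on $T\setminus A$.

\emph{The quotient.} Let $T'$ be obtained from $T$ by collapsing each class to a point. It is a metrizable compactification of $G$ which satisfies (T1). The images of the classes and of the parabolic points of $T$ are parabolic.

Let $z$ be a conical point lying in no class, with $g_n^{-1}z\to a$ and $g_n^{-1}\to w\ne a$. If $a$ and $w$ are inequivalent, then $z$ is conical in $T'$. Otherwise $a,w$ lie in a class $A$, with stabilizer $Q$. Choose $h_n\in Q$ with $h_ng_n^{-1}z$ in a fixed compact subset of $T\setminus A$. Along a subsequence, $h_n\to a'\in A$. By (T1) we must have $h_n^{-1}\to a$, and hence $h_ng_n^{-1}\to a'$. So the sequence $g_nh_n^{-1}$ shows that $z$ is conical in $T'$.

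If $T'\setminus G$ is a single point, then $\cQ=\{G\}$. It cannot have exactly two points, as $G$ is not virtually cyclic. In the remaining case, Yaman's theorem shows that $G$ is hyperbolic relative to $\cQ$ and that $T'=T(\cQ)$.

\emph{The functions.} The continuous functions in $\cF$ descend to $T'$ and separate its points. We must show that they lie in $\cD(\cQ)$. Let $Q$ stabilize the class $A$, and let $a_1,a_2\in Q$ generate a free group of rank two. By non-amenability, every finitely supported function $\varphi$ on a coset $gQ$ satisfies
\[
\sum_{y\in gQ}\varphi(y)^2\le C\sum_{y\in gQ}\sum_{j=1}^2|\varphi(ya_j)-\varphi(y)|^2 .
\]
For continuous $f\in\cF$ and $s>0$, the function $(|f-f(gA)|-s)_+$ is finitely supported on $gQ$. Apply the inequality, let $s\to0$, sum over the cosets and use \eqref{e:path}. We get
\[
\sum_{g\in G}|f(g)-f(gA)|^2\le C'\|df\|^2 .
\]
So $\cQ$ is separating. By Proposition \ref{p:cont}, we also obtain a bounded equivariant injection $\cF\to\cD(\cQ)$. Finally, the map $T\to T'$ sends vertices of $\Gamma(\cP)$ to vertices of $\Gamma(\cQ)$ and is constant on each member of $\cS_0$. By \eqref{e:path}, pulling back along it is a bounded equivariant injection $\cD(\cQ)\to\cF_0$.
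\end{proof}

\section{Vanishing in higher degrees}\label{s:vanish}

Soficity plays no role in this section.

\begin{proposition}\label{p:vanish}
Let $\cQ$ be a separating family. Then $\bb_k(G,\cQ)=0$ for $k\ne1$, and $\bb_1(G,\cQ)$ is an integer combination of the numbers $1/|F|$, with $F\le G$ finite.
\end{proposition}

\begin{proof}
We may assume that $\cQ\ne\{G\}$. Let $X$ be the cusped graph of $(G,\cQ)$, put $T=T(\cQ)$, and let $Y$ be a Rips complex of $X$ with large parameter. For a set $U$ of vertices, let $J(U)$ be the set of vertices on geodesics between points of $U$. Rips's contraction argument \cite[III.$\Gamma$.3.23]{BH} shows that a reduced cycle of $Y$ with vertices in $U$ bounds a chain with vertices in $J(U)$.

For a parabolic point $z$, let $B_z$ be the full subcomplex on the vertices of depth at least $n_0$ in the horoball at $z$. For large $n_0$ these vertex sets are convex \cite[Lemma 3.26]{GM}, so each $B_z$ is acyclic, and no simplex meets two of them. Put $B=\bigsqcup_zB_z$. All simplices have finite stabilizers, and only finitely many orbits are not contained in $B$. The pair $(Y,B)$ thus computes $\bb_*(G,\cQ)$, and
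\begin{equation}\label{e:euler}
\sum_k(-1)^k\bb_k(G,\cQ)=\chi(G,\cQ):=\sum_{\sigma}\frac{(-1)^{\dim\sigma}}{|G_\sigma|},
\end{equation}
where $\sigma$ runs over these orbits. Since $\bb_0(G,\cQ)=0$, it remains to treat the degrees $k\ge2$. We use oriented real cochains, and call a cochain \emph{relative} if it vanishes on $B$.

\smallskip
\noindent\emph{Claim.} A finitely supported relative $k$-cocycle $\omega$ is the coboundary of a finitely supported relative cochain if $k\ge3$, and of a square-summable one if $k=2$.
\smallskip

The claim suffices. Indeed, the finitely supported relative cochains form a finite complex of finitely generated projective $\R G$-modules. By the claim it is exact in degrees at least $3$, so it splits there. The splitting maps are given by matrices over $\R G$ and are therefore bounded. Hence the $\ell^2$-complex is exact in these degrees, and the finitely supported $2$-cocycles are dense in the square-summable ones. By the case $k=2$, the reduced cohomology vanishes in degree two as well.

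To prove the claim, let $\Delta$ be the full simplex on the vertices of $X$. By induction on dimension there is a chain map $\iota\colon C_*(\Delta)\to C_*(Y)$ which is the identity on $C_*(Y)$ and sends each $n$-simplex $\sigma$ to a chain with vertices in $J^n(\sigma)$. The cocycle $\tilde\omega=\omega\circ\iota$ extends $\omega$, and it vanishes on simplices whose vertices lie in a single $B_z$. Geodesics between points near a boundary point stay near that point. So there is $\lambda>0$ such that $\tilde\omega$ vanishes on simplices of diameter less than $\lambda$, measured in a metric on the compact space $X\cup\partial X$. Write $\tilde\omega=\delta\alpha$ on $\Delta$.

Only finitely many $B_z$ have diameter at least $\lambda/3$; call them \emph{large}. Choose an open cover $U_1,\dots,U_N$ of $T$ and vertices $v_i$ of $X$ with $\diam(U_i\cup\{v_i\})<\lambda/3$. We arrange that, whenever $B_z$ is large, $z$ lies in only one $U_i$, and that $v_i\in B_z$ for this $i$. By the Stone--Weierstrass theorem and truncation, there are continuous $\phi_i\in\cD(\cQ)$, supported in $U_i$, with $0\le\phi_i\le1$ and $\max_i\phi_i=1$.

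For a vertex $x$ of $X$, let $\hat x\in T$ be $x$ itself if $x\in G$, and the centre of its horoball otherwise. For a simplex $\sigma$ of $Y$, let $o(\sigma)$ be the sum over $i$ of the oscillation of $\phi_i$ on $\hat\sigma$. By \eqref{e:path},
\begin{equation}\label{e:osc}
\sum_{\sigma\not\subseteq B}o(\sigma)^2<\infty .
\end{equation}

Take independent uniform random variables $u_1,\dots,u_N\in(0,1)$. Put $\psi(x)=v_i$, where $i$ is the least index with $\phi_i(\hat x)\ge u_i$. This is a random simplicial map $Y\to\Delta$. If $\psi$ takes at least three values on $\sigma$, then at least two of the conditions $\phi_i\ge u_i$ are not constant on $\hat\sigma$. Therefore
\begin{equation}\label{e:prob}
\mathbb P(|\psi(\sigma)|\ge2)\le o(\sigma),\qquad \mathbb P(|\psi(\sigma)|\ge3)\le o(\sigma)^2 .
\end{equation}
Let $h$ be the prism homotopy from $\psi$ to the inclusion, for a fixed ordering of the vertices. Then $h(\sigma)$ has its vertices in $\sigma\cup\psi(\sigma)$, and
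\[
\omega=\delta\beta,\qquad\text{where }\beta=\psi^*\alpha+h^*\tilde\omega .
\]

The cochain $\beta$ is relative. Indeed, $\psi$ is constant on $B_z$, so $\psi^*\alpha$, which has positive degree, vanishes there. If $B_z$ is large, then $\psi(B_z)\subseteq B_z$. If not, then $B_z\cup\psi(B_z)$ has diameter less than $\lambda$. In both cases $h^*\tilde\omega$ vanishes on $B_z$.

By \eqref{e:null}, all but finitely many simplices $\sigma\not\subseteq B$ satisfy $\diam(\sigma\cup\hat\sigma)<\lambda/3$, and hence $\diam(\sigma\cup\psi(\sigma))<\lambda$. So $h^*\tilde\omega$ is supported in a finite set which does not depend on $\psi$, and it is uniformly bounded.

If $k\ge3$, then $\psi^*\alpha$ vanishes on $\sigma$ unless $|\psi(\sigma)|\ge3$. By \eqref{e:osc} and \eqref{e:prob}, $\beta$ is almost surely finitely supported. If $k=2$, then $|\E\,\psi^*\alpha(\sigma)|\le C\,o(\sigma)$, where $C$ bounds $\alpha$ on the pairs $(v_i,v_j)$. So $\E\beta$ is square-summable, and $\omega=\delta(\E\beta)$.
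\end{proof}

\section{The values of the first \texorpdfstring{$\ell^2$}{l2}-Betti number}\label{s:values}

We exclude the elementary pairs. For those, $G$ is virtually cyclic or $\cP=\{G\}$, and $\bb_1(G,\cH)=0$ for every $\cH\supseteq\cP$.

\begin{theorem}\label{t:main}
Let $G$ be a finitely generated sofic group whose finite subgroups have order dividing $m$, and let $(G,\cP)$ be a non-elementary relatively hyperbolic pair. Let $\cH\supseteq\cP$ be a finite family of infinite finitely generated subgroups. Then
\[
\bb_1(G,\cH)\in\tfrac1m\Z .
\]
More precisely, $G$ is hyperbolic relative to a separating family $\cQ$, possibly $\{G\}$, such that:
\begin{enumerate}
\item[(i)] every member of $\cH$ is conjugate into a member of $\cQ$;
\item[(ii)] $\bb_1(G,\cH)=\bb_1(G,\cQ)=-\chi(G,\cQ)$, and $\bb_k(G,\cQ)=0$ for $k\ne1$;
\item[(iii)] $\bb_1(G)=\bb_1(G,\cH)+\sum_{Q\in\cQ}\bb_1(Q)$, and $\bb_k(G)=\sum_{Q\in\cQ}\bb_k(Q)$ for $k\ge2$.
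\end{enumerate}
\end{theorem}

\begin{proof}
Go through the members $H$ of $\cH$ in turn. If $H$ has infinite intersection with a parabolic stabilizer, do nothing. Otherwise it contains a loxodromic element $h$, and we add $E(h)$ to the peripheral structure. We arrive at a non-elementary pair $(G,\cP')$ with two properties. Each $P\in\cP'$ has a subgroup of finite index contained in a member of $\cH$. For each $H\in\cH$ there is a parabolic point $z_H$ with $H\cap G_{z_H}$ infinite.

Apply Section \ref{s:main} to $\cP'$. Let $\cS_0$ consist of the translates of the pairs $\{z_H,hz_H\}$ with $hz_H\neq z_H$, where $h$ runs over a finite generating set of $H$. We check that $\cF_0$ and $\cD(\cH)$ consist of the same functions on $G$.

A function $f\in\cF_0$ lies in $\cD(\cH)$ by \eqref{e:path}, if we put $f(gH)=f(gz_H)$. Conversely, let $f\in\cD(\cH)$. Write $P\in\cP'$ as a finite union $\bigsqcup_jP_0p_j$, with $P_0\le H\in\cH$. Put $f(gP)=f(gH)$ for one representative $g$ of each coset. Comparing $f(yp_j)$ with $f(y)$ for $y\in gP_0$, we see from \eqref{e:path} that $f\in\cD(\cP')$. For $H\in\cH$, taking limits along $g(H\cap G_{z_H})$ gives $f(gz_H)=f(gH)$ for all $g$. So $f\in\cF_0$.

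By the closed graph theorem and \eqref{e:dim}, $\dim\cF_0=1+\bb_1(G,\cH)$. For every $\eps>0$, Propositions \ref{p:null} and \ref{p:periph} give a separating family $\cQ$ with
\[
\bb_1(G,\cH)-\eps\le\bb_1(G,\cQ)\le\bb_1(G,\cH).
\]
The middle term lies in $\frac1m\Z$, by Proposition \ref{p:vanish}. Since $\eps$ is arbitrary, $\bb_1(G,\cH)\in\frac1m\Z$. Taking $\eps<1/m$ now forces equality, and (ii) follows from Proposition \ref{p:vanish} and \eqref{e:euler}. Statement (i) holds because the orbit $Hz_H$ lies in one equivalence class. Statement (iii) follows from (ii) and \eqref{e:les}.
\end{proof}

\begin{corollary}
Let $G$, $\cP$ and $m$ be as in Theorem \ref{t:main}, and suppose that $\bb_1(P)=0$ for all $P\in\cP$.
\begin{enumerate}
\item[(i)] We have $\bb_1(G)\in\frac1m\Z$. If $G$ is the fundamental group of a closed $4$-manifold, then all the $L^2$-Betti numbers of its universal cover lie in $\frac1m\Z$.
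\item[(ii)] The group $G$ is hyperbolic relative to a finite family $\cQ$ consisting of some amenable members of $\cP$ and of representatives of the conjugacy classes of maximal non-amenable subgroups with $\bb_1=0$. Moreover $\bb_1(G)=-\chi(G,\cQ)$, and $\bb_k(G)=\sum_{Q\in\cQ}\bb_k(Q)$ for all $k\ge2$.
\end{enumerate}
\end{corollary}

\begin{proof}
By \eqref{e:les}, $\bb_1(G,\cP)=\bb_1(G)$. Apply Theorem \ref{t:main} with $\cH=\cP$, in which case $\cP'=\cP$. For a closed $4$-manifold $M$ with infinite fundamental group, Poincar\'e duality gives $\bb_0=\bb_4=0$, $\bb_3=\bb_1$ and $\bb_2=\chi(M)+2\bb_1$. This proves (i).

By Theorem \ref{t:main}(iii), each $Q\in\cQ$ has $\bb_1(Q)=0$. By Proposition \ref{p:periph}, the amenable ones belong to $\cP$. It remains to show that a non-amenable subgroup $N$ with $\bb_1(N)=0$ is conjugate into a member of $\cQ$, and we may assume that $\cQ\neq\{G\}$. We have $H^1(N,\ell^2N)=0$ by \cite{PT}. So every $f\in\cD(\cQ)$ restricts on $N$ to a constant plus a square-summable function. As $\cQ$ is separating, $N$ has only one limit point in $T(\cQ)$. Hence it fixes a parabolic point.
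\end{proof}

\begin{corollary}
Let $G$ be a non-elementary sofic hyperbolic group. Every infinite finitely generated subgroup $H$ lies in a quasiconvex, almost malnormal subgroup $Q$ with $\bb_1(Q)\le\bb_1(H)$. If $\bb_1(H)<\bb_1(G)$, then $Q$ has infinite index.
\end{corollary}

\begin{proof}
Finite subgroups of $G$ have bounded order. Apply Theorem \ref{t:main} with $\cP=\emptyset$ and $\cH=\{H\}$, and let $Q\ge H$ be a conjugate of a member of $\cQ$. Peripheral subgroups are undistorted and almost malnormal \cite{Os}, so $Q$ is quasiconvex. By part (iii) and \eqref{e:les},
\[
\bb_1(Q)\le\bb_1(G)-\bb_1(G,\{H\})\le\bb_1(H).
\]
A subgroup $Q$ of finite index would have $\bb_1(Q)\ge\bb_1(G)$.
\end{proof}

\end{document}
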